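\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\Um}{\underline{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{\Large\bf Non-Existence of Attached Solutions to the Steady Prandtl Equations beyond Hartree's Deceleration Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How fast can the outer flow slow down without separating a laminar boundary layer? Among self-similar solutions of the steady Prandtl equations the answer is classical. The limiting outer velocity is $U\sim x^{-m_*}$, where $m_*\approx0.0904$ is Hartree's exponent, and the limiting layer has zero skin friction. Beyond that class, the available separation theorems ask for special inflow profiles or for a pressure gradient bounded away from zero. In this paper we prove that Hartree's rate is optimal among all pressure distributions and all inflow profiles without velocity overshoot. Every attached layer satisfies $x_2^{m_*}U(x_2)\ge c_*x_1^{m_*}\min_{[0,x_1]}U$ for $x_1<x_2$, with an absolute constant $c_*>0$. No sign or size condition is imposed on the pressure gradient. In particular, for $U=(1+x)^{-m}$ a global attached layer exists if and only if $m\le m_*$. We also show that a layer which achieves the optimal rate must approach Hartree's zero-friction profile in the mean. The proof rests on a new monotonicity formula, derived from a Hopf lemma for a linear operator that degenerates at the wall.
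\end{abstract}

\section{Introduction and Main Results}

A steady two-dimensional laminar boundary layer along the wall $y=0$ is described by the Prandtl system
\begin{equation}\label{P}
\left\{\begin{array}{ll}
uu_x+vu_y-u_{yy}=-p'(x),\qquad u_x+v_y=0,\\[2pt]
u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u(x,y)=U(x),
\end{array}\right.
\end{equation}
for $0<x<X\le\infty$ and $y>0$. Here $(u,v)$ is the velocity. The outer velocity $U$ is a given smooth positive function on $[0,X)$, and the pressure obeys Bernoulli's law $p'=-UU'$. We prescribe an inflow profile without overshoot:
\begin{equation}\label{data}
u(0,y)=u_0(y)\le U(0).
\end{equation}
A solution will be called \emph{attached} on $[0,X)$ if
\begin{itemize}
\item $u,u_x,u_y,u_{yy},v,v_y$ are continuous on $[0,X)\times[0,\infty)$;
\item $u,u_y,u_{yy}$ are bounded on $[0,\bar x]\times[0,\infty)$ for each $\bar x<X$;
\item $u>0$ for $y>0$.
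\end{itemize}
The skin friction $u_y(x,0)$ is allowed to vanish, and $u$ need not be monotone in $y$.

The existence theory for \eqref{P} is due to Oleinik \cite{OS}. Her solutions are attached and have positive skin friction. They exist locally, in particular for data in the class
\begin{align*}
\cK=\{u_0\in C_b^{3,\alpha}([0,\infty)):\ &u_0(0)=0,\ u_0'(0)>0,\ u_0'\ge0,\ u_0(\infty)=U(0),\\
&u_0''(y)-p'(0)=O(y^2)\ \text{as }y\to0\},
\end{align*}
and they are global when $p'\le0$. For $U$ proportional to a nonnegative power of $x$, Serrin \cite{Se} proved that they converge downstream to self-similar profiles.

When $p'>0$, the solution may end at a separation point, where the skin friction tends to zero; see Matsui and Shirota \cite{MS}. Caffarelli and E announced separation for $p'\ge c>0$ under a structural condition on $u_0$ \cite{E}. Dalibard and Masmoudi \cite{DM} proved separation, with Goldstein's square-root law, for $p'=1$ and well-prepared data. Shen, Wang and Zhang \cite{SWZ} obtained separation for $p'\ge c>0$ and data in $\cK$ of small slope. Other separation rates for $p'=1$ are studied in \cite{DGIM}. In \cite{E,DM,SWZ,DGIM} the pressure gradient is strong enough to stop the outer flow itself within a finite distance. These results therefore do not determine how much deceleration an attached layer can bear.

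That question goes back to Prandtl \cite{Pr}, whose approximate calculation suggested a decay of $U$ like $x^{-1/10}$; see also \cite[Chapter X]{Sch}. The self-similar case is well understood. For $U=(1+x)^{-m}$, self-similar solutions are governed by the Falkner--Skan equation
\begin{equation}\label{FS}
f'''+ff''=b\,(1-f'^2),\qquad f(0)=f'(0)=0,\qquad b=\frac{2m}{1-m}.
\end{equation}
Let $b_*$ be the largest $b>0$ for which the solution $f(t)$ of \eqref{FS} with $f''(0)=0$ satisfies $f'<1$ for all $t>0$, and put
\[
m_*=\frac{b_*}{2+b_*}.
\]
The number $b_*$ is the limit, found by Hartree \cite{Ha}, beyond which \eqref{FS} has no solution with $0<f'<1$; see \cite[Chapter XIV]{H}. Numerically $b_*\approx0.1988$ and $m_*\approx0.0904$. We prove in Lemma \ref{ode} that $b_*$ is well defined and that $0<b_*<\frac12$, and we use no numerical information. The solution with $b=b_*$ and $f''(0)=0$ is \emph{Hartree's zero-friction profile}.

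It is a working principle of aerodynamics, associated with Stratford \cite{St}, that the fastest pressure rise is obtained by keeping the skin friction at zero. For laminar flow this suggests that no pressure distribution can beat the rate $x^{-m_*}$. Comparison with self-similar solutions does not prove this, since it requires a pointwise inequality for the normalized pressure gradient. It does not exclude, for example, a better result from steep rises alternating with plateaus or accelerations. To our knowledge, the optimal rate among all pressure distributions has not been determined before.

Write $\Um(x)=\min_{[0,x]}U$. We prove the following three theorems.

\begin{Theorem}\label{T1}
There is an absolute constant $c_*\in(0,1)$ with the following property. Suppose that
\[
x_2^{m_*}U(x_2)<c_*\,x_1^{m_*}\Um(x_1)\qquad\text{for some }0<x_1<x_2<X.
\]
Then the problem \eqref{P}--\eqref{data} has no attached solution on $[0,X)$, whatever the profile $u_0$.
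\end{Theorem}

\begin{Remark}
A global attached layer thus forces $U(x)\ge c\,x^{-m_*}$ for $x\ge1$. If $U$ is smooth, positive and nonincreasing on $[0,\infty)$ and $\liminf_{x\to\infty}x^{m_*}U(x)=0$, then Theorem \ref{T1} and Lemma \ref{cont} show that Oleinik's solution separates for every $u_0\in\cK$. The separation distance has an upper bound that does not depend on $u_0$.
\end{Remark}

The exponent is sharp, and it is attained by layers with positive skin friction.

\begin{Theorem}\label{T2}
Let $U=(1+x)^{-m}$ with $m>0$.

{\rm(i)} If $m>m_*$, then \eqref{P}--\eqref{data} has no attached solution on $[0,X)$ when $X>X_m:=(2^m/c_*)^{1/(m-m_*)}$. For every $u_0\in\cK$, Oleinik's solution ends at a point $x^*\le X_m$, and $u_y(x,0)\to0$ as $x\to x^*$.

{\rm(ii)} If $m\le m_*$, then there are data $u_0\in\cK$ for which Oleinik's solution is global and $u_y(x,0)>0$ for all $x\ge0$.
\end{Theorem}

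The last theorem identifies the optimal layers. Let
\begin{equation}\label{psi}
\psi(x,y)=\int_0^yu(x,z)\,dz,\qquad \ell(x)=\Big(2\int_0^xU\Big)^{1/2}.
\end{equation}
Denote by $q(x,\eta)$ the value of $u/U$ at the point where $\psi=\ell(x)\eta$. Define $q_*$ by $q_*(f(t))=f'(t)$, where $f$ is Hartree's zero-friction profile.

\begin{Theorem}\label{T3}
Let $(u,v)$ be an attached solution of \eqref{P}--\eqref{data} on $[0,\infty)$, with $U$ arbitrary. Then either $x^{m_*}U(x)\to\infty$ as $x\to\infty$, or
\[
\int_1^\infty\!\!\int_K|q(x,\eta)-q_*(\eta)|^2\,d\eta\,\frac{dx}{x}<\infty
\qquad\text{for every compact }K\subset(0,\infty).
\]
\end{Theorem}

\begin{Remark}
Theorems \ref{T1}--\ref{T3} establish the zero-friction principle for laminar layers at the level of the decay rate. We do not determine the best constant $c_*$, nor the exact optimal pressure on a given finite interval.
\end{Remark}

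Our use of a Hopf lemma at the wall follows the work of Li, Wang and Xin \cite{LWX} on the compressible Navier--Stokes equations with vacuum. They pass to Lagrangian coordinates and extract a linear scalar operator that degenerates on the boundary. The solution class then imposes one boundary condition too many, and a Hopf lemma gives non-existence. Here the stream function is the Lagrangian label, and the degeneracy comes from the vanishing of $u$ at the wall. The two conditions are no slip and the absence of reverse flow.

The main step is the construction of the linear operator. After a change of unknown, a convexity property of the Prandtl equations shows that every attached layer, however far from Hartree's, satisfies one fixed linear differential inequality. The pressure enters this inequality only as an additive term, which can be integrated in $x$. Averaging a logarithm in the evolution variable is a device known from linear principal eigenvalue problems \cite{HSV}.

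Section 2 derives the monotonicity formula and Theorem \ref{T1}. Section 3 treats power laws, and Section 4 proves Theorem \ref{T3}.

\section{Proof of Theorem \ref{T1}}

\subsection{Reformulation of Theorem \ref{T1}}

Let $(u,v)$ be an attached solution of \eqref{P}--\eqref{data}. For each $x$, the map $y\mapsto\psi(x,y)$ is an increasing bijection of $[0,\infty)$, and $\psi_x=-v$. We use the von Mises variables $(x,\psi)$ and set $w=u^2$. Then
\[
w_\psi=2u_y,\qquad \sqrt w\,w_{\psi\psi}=2u_{yy},\qquad w_x=2(uu_x+vu_y),
\]
so that
\begin{equation}\label{VM}
w_x=\sqrt w\,w_{\psi\psi}+2UU',\qquad w(x,0)=0.
\end{equation}
The function $w$ is continuous, and it is positive and $C^{2,1}$ for $\psi>0$. On compact $x$-intervals, $w$, $w_\psi$ and $w_x$ are bounded, and hence $w\le C\psi$. The defect $g=U^2-w$ satisfies
\begin{equation}\label{geq}
g_x=\sqrt w\,g_{\psi\psi},\qquad g(x,0)=U(x)^2,\qquad g(0,\psi)\ge0.
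\end{equation}
We begin with a weak maximum principle.

\begin{Lemma}\label{wmp}
Let $\bar x<X$, and let $d\in C^{2,1}((0,\bar x]\times(0,\infty))$ be bounded above. Suppose that $\limsup d\le0$ at every boundary point with $x=0$ or $\psi=0$, and that $d_x\le\sqrt w\,d_{\psi\psi}$ wherever $d>0$. Then $d\le0$.
\end{Lemma}
\textbf{Proof.} Take $M>2\sup\sqrt w$. If $d$ is positive somewhere, then for small $\varepsilon>0$ the function $d-\varepsilon(\psi^2+Mx)$ has a positive maximum in $(0,\bar x]\times(0,\infty)$. At that point $\varepsilon M\le d_x\le\sqrt w\,d_{\psi\psi}\le2\varepsilon\sqrt w$, which is impossible.\qed

The next two lemmas bound the defect from below and the length $\ell$ from above. We write $\erfc\eta=\frac2{\sqrt\pi}\int_\eta^\infty e^{-s^2}ds$.

\begin{Lemma}\label{low}
For $0<x<X$ and $\psi\ge0$,
\[
g(x,\psi)\ge\tfrac34\,\Um(x)^2\erfc\big(\psi/\ell(x)\big).
\]
\end{Lemma}
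\textbf{Proof.} Fix $\bar x$ and let $\underline g=\frac34\Um(\bar x)^2\erfc(\psi/\ell(x))$ for $0<x\le\bar x$. Since $\ell\ell'=U$, we have $\underline g_x=\frac U2\underline g_{\psi\psi}$ and $\underline g_{\psi\psi}\ge0$. Where $\underline g>g$ we have $g<\frac34U^2$, and so $\sqrt w>U/2$. Thus $d=\underline g-g$ satisfies $d_x\le\sqrt w\,d_{\psi\psi}$ there. The boundary hypothesis of Lemma \ref{wmp} follows from \eqref{geq}, also at the corner $(0,0)$. Hence $d\le0$, and we take $x=\bar x$.\qed

\begin{Lemma}\label{len}
For $0<x<X$,
\[
2x\,\Um(x)\le\ell(x)^2\le7x\,U(x).
\]
\end{Lemma}
\textbf{Proof.} The first inequality is clear. For the second we test the equation with a weight, as in \cite[Section 3]{SWZ}. Fix $\bar x$, and put
\[
\Lambda=\ell(\bar x),\qquad \zeta(\psi)=\Lambda\sin(\psi/\Lambda),\qquad I(x)=\int_0^{\pi\Lambda}\zeta g\,d\psi\ge0.
\]
The function $E=U^3-w^{3/2}$ is $C^1$ in $\psi$ up to $\psi=0$. It satisfies $0\le E\le\frac32Ug$ and $g_x=-\sqrt w\,w_{\psi\psi}\ge\frac23E_{\psi\psi}$. Integrating by parts twice gives
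\[
I'\ge\frac23\Big(E(x,0)+E(x,\pi\Lambda)-\Lambda^{-2}\int_0^{\pi\Lambda}\zeta E\,d\psi\Big)\ge\frac23U^3-\Lambda^{-2}UI.
\]
Since $\Lambda^{-2}\int_0^{\bar x}U=\frac12$, it follows that $I(\bar x)\ge\frac23e^{-1/2}\int_0^{\bar x}U^3$. On the other hand, $I(\bar x)\le2\Lambda^2U(\bar x)^2$. By H\"older's inequality,
\[
\frac{\Lambda^6}{8}\le\bar x^2\int_0^{\bar x}U^3\le5\bar x^2\Lambda^2U(\bar x)^2,
\]
which proves the claim.\qed

We now introduce G\"ortler's scaling \cite{Go}:
\begin{equation}\label{var}
\xi=\log\ell,\qquad \eta=\frac\psi\ell,\qquad b=-\frac{d\log U}{d\xi},\qquad W=q^2=\frac w{U^2},\qquad G=1-W.
\end{equation}
Using only $\ell\ell'=U$, equation \eqref{VM} becomes
\begin{equation}\label{Weq}
W_\xi=\sqrt W\,W_{\eta\eta}+\eta W_\eta-2b(\xi)(1-W).
\end{equation}
The function $b(\xi)$ is arbitrary. By Lemma \ref{low}, $0<q<1$ for $\eta>0$. Moreover, on each compact interval of $\xi$,
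\begin{equation}\label{bds}
q^2\le C\eta,\qquad 0\le-\log G\le C(1+\eta^2).
\end{equation}
Theorem \ref{T1} will be a consequence of the following monotonicity formula.

\begin{Theorem}\label{mono}
There is a universal continuous function $\chi>0$ on $(0,\infty)$, with $\int_0^\infty\chi\,d\eta=1$ and $\int_0^\infty\eta^2\chi\,d\eta<\infty$, such that for every attached solution of \eqref{P}--\eqref{data} the quantity
\[
\cE(x)=\int_0^\infty\chi(\eta)\log\Big(\ell(x)^{2b_*}\,g\big(x,\ell(x)\eta\big)\Big)\,d\eta
\]
is nondecreasing on $(0,X)$. More precisely, for each compact $K\subset(0,\infty)$ there is $c_K>0$, depending only on $K$, such that
\begin{equation}\label{monoineq}
\cE(x_2)-\cE(x_1)\ge c_K\int_{\xi_1}^{\xi_2}\!\!\int_K\chi\,(q-q_*)^2\,d\eta\,d\xi
\end{equation}
whenever $0<x_1<x_2<X$ and $\xi_i=\log\ell(x_i)$.
\end{Theorem}

\noindent\textbf{Proof of Theorem \ref{T1}, assuming Theorem \ref{mono}.} Let $C_0=-\int_0^\infty\chi\log(\frac34\erfc\eta)\,d\eta$, a finite absolute constant. Lemma \ref{low} and the bound $g\le U^2$ give
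\begin{equation}\label{Ebds}
2\log(\Um\,\ell^{b_*})-C_0\le\cE\le2\log(U\ell^{b_*}).
\end{equation}
Since $\cE(x_2)\ge\cE(x_1)$, we obtain
\[
U(x_2)\ell(x_2)^{b_*}\ge e^{-C_0/2}\,\Um(x_1)\ell(x_1)^{b_*}.
\]
By Lemma \ref{len},
\[
U(x_2)^{1+b_*/2}(7x_2)^{b_*/2}\ge e^{-C_0/2}\,\Um(x_1)^{1+b_*/2}(2x_1)^{b_*/2}.
\]
Raising this to the power $2/(2+b_*)$ gives $x_2^{m_*}U(x_2)\ge c_*x_1^{m_*}\Um(x_1)$, where $c_*=(2/7)^{m_*}e^{-C_0/(2+b_*)}$.\qed

\subsection{Proof of Theorem \ref{mono}}

We first construct Hartree's profile. Its existence is classical, but we also need the two-sided bound below.

\begin{Lemma}\label{ode}
The number $b_*$ is well defined, and $0<b_*<\frac12$. The solution of \eqref{FS} with $b=b_*$ and $f''(0)=0$ satisfies $0<f'<1$ and $f''>0$ for $t>0$, and $f'(\infty)=1$. Moreover,
\begin{equation}\label{Rbd}
\frac f2<R:=\frac{f''}{1-f'}\le f+1\qquad\text{for all }t>0.
\end{equation}
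\end{Lemma}
\textbf{Proof.} For $b>0$ let $f$ solve \eqref{FS} with $f''(0)=0$, and let $[0,t_b)$ be the maximal interval on which $|f'|<1$. With $\Phi=\int_0^tf$ we have $(e^\Phi f'')'=be^\Phi(1-f'^2)$. Thus $0<f''\le bt$ and $f'>0$ on $(0,t_b)$. If $t_b<\infty$, then $f'(t_b)=1$ and $f''(t_b)>0$. The set $S=\{b>0:t_b<\infty\}$ is therefore open.

If $b\ge\frac12$, then on $(0,t_b)$
\[
\big(f''-f(1-f')\big)'=(1-f')\big(b(1+f')-f'\big)\ge\tfrac12(1-f')^2.
\]
So $t_b=\infty$ would give $f''\ge c>0$ for $t\ge1$, which is absurd. Hence $[\frac12,\infty)\subset S$.

Now let $b<\frac12$. We have $R'=R^2-fR+b(1+f')$, and so $N=R-f/2$ satisfies
\[
N'=N^2+\phi,\qquad \phi=b-\big(\tfrac12-b\big)f'-\tfrac14f^2,\qquad N(0)=0.
\]
The function $\phi$ is strictly decreasing on $[0,t_b)$, and $\phi(0)>0$. Thus $N>0$ for small $t>0$. Suppose that $N$ has a first zero $t_0\in(0,t_b)$. Then $\phi(t_0)\le0$, and the identity $(Ne^{-\int N})'=\phi e^{-\int N}$ shows that $N<0$ on $(t_0,t_b)$. There $-(\log(1-f'))'=R<t/2$, so $t_b=\infty$. Consequently
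\[
T=\{b\in(0,\tfrac12): N(t)<0\text{ for some }t\in(0,t_b)\}
\]
is open and disjoint from $S$, and $N>0$ on $(0,t_b)$ for every $b\in(0,\frac12)\setminus T$.

As $b\to0$ we have $f=bt^3/6+O(b^2)$ in $C^2[0,4]$, and hence $N(4)=-\frac43b+O(b^2)$. All small $b$ thus belong to $T$. It follows that $b_*=\max\big((0,\infty)\setminus S\big)$ exists and lies in $(0,\frac12)$. Since $b_*$ is a limit of points of $S$, it is not in $T$. This proves $R>f/2$, which implies $f'\to1$.

Finally, $M=R-f$ satisfies $M'\ge M^2-1$ wherever $M\ge0$. Since $M$ does not blow up, $M\le1$.\qed

From now on $f$ is this profile. A prime on $f$ means $d/dt$, and a prime on a function of $\eta=f(t)$ means $d/d\eta$. The function $W_*=q_*^2$ is a steady solution of \eqref{Weq} with $b=b_*$, because $W_*'=2f''$ and $\sqrt{W_*}\,W_*''=2f'''$.

Equation \eqref{Weq} can be written as
\[
(\log G)_\xi=q\big[(\log G)_{\eta\eta}+(\log G)_\eta^2\big]+\eta(\log G)_\eta+2b.
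\]
We take as the new unknown
\[
Y=Y(q)=\int_0^q\frac{2s^2}{1-s^2}\,ds=\log\frac{1+q}{1-q}-2q.
\]
Then $(\log G)_\eta=-Y_\eta/q$ and $q_\eta=(1-q^2)Y_\eta/(2q^2)$, and therefore
\begin{equation}\label{Yeq}
(\log G)_\xi=-Y_{\eta\eta}+\frac{1+q^2}{2q^3}\,Y_\eta^2-\frac\eta q\,Y_\eta+2b.
\end{equation}
For any number $\sigma$, completing the square gives
\begin{equation}\label{square}
\frac{1+q^2}{2q^3}Y_\eta^2-\frac\eta qY_\eta=\sigma Y_\eta-\Theta+\frac{1+q^2}{2q^3}(Y_\eta-\Theta_\sigma)^2,
\end{equation}
where
\[
\Theta(\eta,\sigma,q)=\frac{q(\eta+\sigma q)^2}{2(1+q^2)},\qquad
\Theta_\sigma=\frac{q^2(\eta+\sigma q)}{1+q^2}=q\,\Theta_\eta .
\]
We choose $\sigma=\sigma(\eta)$ so that the square vanishes on Hartree's profile. That is, we set
\begin{equation}\label{sig}
Y_*=Y(q_*),\qquad Z=Y_*'=\frac{2q_*R}{1+q_*},\qquad \sigma=\frac{1+q_*^2}{q_*^3}Z-\frac\eta{q_*}.
\end{equation}
The lower bound in \eqref{Rbd} gives the sign on which the argument depends:
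\begin{equation}\label{sigpos}
\sigma>\frac{\eta(1-q_*)}{q_*^2(1+q_*)}>0.
\end{equation}
Regard $\Theta$ as a function of $(\eta,\sigma,Y)$, and let $V(\eta)=\Theta_Y(\eta,\sigma(\eta),Y_*(\eta))$. Define the linear operator
\[
LD:=-D_{\eta\eta}+\sigma D_\eta-VD.
\]
It depends neither on the solution nor on the pressure.

\begin{Lemma}\label{ineq}
For every compact $K\subset(0,\infty)$ there is $c_K>0$ such that every attached solution satisfies
\begin{equation}\label{lin}
L(Y-Y_*)\le(\log G)_\xi-2(b-b_*)-c_K\mathbf 1_K(\eta)(q-q_*)^2\qquad\text{for }\eta>0.
\end{equation}
Furthermore, $LZ=Z/q_*$.
\end{Lemma}
\textbf{Proof.} Write $2\Theta=\eta^2\theta_1+2\eta\sigma\theta_2+\sigma^2\theta_3$ with $\theta_j=q^j/(1+q^2)$. The derivatives $k_j=d\theta_j/dY$ are
\[
k_1=\frac{(1-q^2)^2}{2q^2(1+q^2)^2},\qquad
k_2=\frac{1-q^2}{q(1+q^2)^2},\qquad
k_3=\frac{(1-q^2)(3+q^2)}{2(1+q^2)^2}.
\]
All three decrease on $0<q<1$. Hence each $\theta_j$ is a concave function of $Y$, and by \eqref{sigpos} so is $\Theta$. Keeping the concavity gap of $\theta_1$ only, we get
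\[
\Theta(\eta,\sigma,Y)\le\Theta(\eta,\sigma,Y_*)+V(Y-Y_*)-\frac{\eta^2}2\int_{q_*}^q\big(k_1(q_*)-k_1(s)\big)\frac{2s^2}{1-s^2}\,ds.
\]
The derivative of $k_1$ is strictly negative on $(0,1)$. So for $\eta\in K$ we have $|k_1(q_*)-k_1(s)|\ge c|s-q_*|$ for all $s\in(0,1)$. Also $s\ge q_*/2$ between $q_*$ and $(q+q_*)/2$. The subtracted term is thus nonnegative for all $\eta$, and at least $c_K(q-q_*)^2$ for $\eta\in K$.

By \eqref{Yeq} and \eqref{square},
\[
(\log G)_\xi\ge-Y_{\eta\eta}+\sigma Y_\eta-\Theta(\eta,\sigma,Y)+2b,
\]
while
\begin{equation}\label{base}
0=-Y_*''+\sigma Y_*'-\Theta(\eta,\sigma,Y_*)+2b_*.
\end{equation}
Subtracting and using the concavity estimate proves \eqref{lin}.

Next differentiate \eqref{base} in $\eta$. The terms containing $\sigma'$ cancel, because $\Theta_\sigma=Z$ on Hartree's profile. What remains is $LZ=\Theta_\eta=Z/q_*$.\qed

We use the positive function $Z$ to put $L$ in divergence form. With $\Phi=\int_0^tf$ as before, we have $d\Phi/d\eta=\eta/q_*$. Hence $\mu=e^\Phi(1-q_*^2)^2/q_*^2$ satisfies $\mu'=-\sigma\mu$. Set
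\[
A=\mu Z^2=4e^\Phi f''^2.
\]
Since $LZ=Z/q_*$, every $C^2$ function $\varphi$ satisfies
\begin{equation}\label{div}
\mu Z\,L(Z\varphi)=-(A\varphi')'+\frac A{q_*}\varphi.
\end{equation}
Near the wall $f=b_*t^3/6+O(t^7)$. Writing $\asymp$ for two-sided bounds, we obtain
\begin{equation}\label{near}
q_*\asymp\eta^{2/3},\qquad Z\asymp\eta,\qquad Y_*\asymp\eta^2,\qquad A\asymp\eta^{2/3}\qquad\text{for }0<\eta\le1.
\end{equation}
By \eqref{FS} and \eqref{Rbd},
\[
\frac d{dt}\log A=-f+\frac{2b_*(1+f')}R\le-f+\frac4f.
\]
Together with \eqref{Rbd} and \eqref{sig}, this gives
\begin{equation}\label{far}
c\le Z\le\eta+1,\qquad Y_*\le C\eta^2,\qquad A\le Ce^{-\eta^2/3}\qquad\text{for }\eta\ge1.
\end{equation}

\begin{Lemma}\label{weight}
The equation $(Ah')'=Ah/q_*$ has a positive, nonincreasing and bounded solution on $(0,\infty)$, with $|Ah'|\le Ce^{-\eta^2/3}$ for $\eta\ge1$.
\end{Lemma}
\textbf{Proof.} For $n\ge2$, the solution $h_n$ with $h_n(n)=0$ and $h_n'(n)=-1$ is positive and decreasing on $(0,n)$. Normalize $(h_n(1),h_n'(1))$ to a unit vector and pass to a subsequence. The limit is a nontrivial solution with $h\ge0$ and $h'\le0$. If $h$ vanished at a point, it would vanish on a half-line, and hence identically. So $h>0$.

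By \eqref{near}, $1/A$ and $A/q_*$ are integrable near $0$. Gronwall's inequality for the pair $(h,Ah')$ shows that $h$ is bounded.

The function $Ah'$ is nonpositive and increasing. Its limit at infinity is zero, since otherwise $h'\le-c/A$ and $h$ would become negative. Thus $-Ah'(\eta)=\int_\eta^\infty Ah/q_*$, and the bound follows from \eqref{far}.\qed

Define
\[
\chi=\mu Zh=Ah/Z.
\]
Then $\chi\asymp\eta^{-1/3}$ near $0$, and $\chi\le Ce^{-\eta^2/3}$ for $\eta\ge1$. We multiply $h$ by a constant so that $\int_0^\infty\chi=1$.

The following Hopf lemma for $L$ supplies the contradiction. The relevant boundary exponent is $4/3$.

\begin{Proposition}\label{hopf}
Let $D\in C^2(0,\infty)$ and a measurable function $F$ satisfy $|D|+|F|\le C(1+\eta^2)$ and
\[
LD\le F\ \text{ in }(0,\infty),\qquad \lim_{\eta\to0}\frac{D(\eta)}\eta=0,\qquad \int_0^\infty\chi F\,d\eta<0.
\]
Then
\[
\limsup_{\eta\to0}\frac{D(\eta)}{\eta^{4/3}}<0.
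\]
\end{Proposition}
\textbf{Proof.} Let $\varphi=D/Z$ and
\[
J=A(h\varphi'-h'\varphi)=Ah^2(\varphi/h)'.
\]
By \eqref{div} and the equation for $h$, we have $-J'=\chi LD\le\chi F$.

By \eqref{far}, $|\varphi|\le C\eta^2$ for $\eta\ge1$. The mean value theorem gives points $\eta_n\in(n,n+1)$ with $|\varphi'(\eta_n)|\le Cn^2$. Then $J(\eta_n)\to0$ by \eqref{far} and Lemma \ref{weight}. Integrating from $\eta$ to $\eta_n$ and letting $n\to\infty$, we find
\[
J(\eta)\le\int_\eta^\infty\chi F\le-c<0\qquad\text{for all small }\eta.
\]
By \eqref{near}, it follows that $(\varphi/h)'\le-c\eta^{-2/3}$ for small $\eta$, with a new constant $c>0$. Since $\varphi/h\to0$ as $\eta\to0$, we obtain $\varphi/h\le-3c\eta^{1/3}$. As $D=Zh\cdot(\varphi/h)$ and $Zh\asymp\eta$, the conclusion follows.\qed

\noindent\textbf{Proof of Theorem \ref{mono}.} Fix $0<x_1<x_2<X$ and a compact set $K$. Put
\[
D(\eta)=\int_{\xi_1}^{\xi_2}\big(Y(q(\xi,\eta))-Y_*(\eta)\big)\,d\xi .
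\]
This function is $C^2$ on $(0,\infty)$. Integrating \eqref{lin} in $\xi$ and using $b=-d\log U/d\xi$, we get $LD\le F$, where
\[
F(\eta)=\Big[\log\big(\ell^{2b_*}U^2G(\xi,\eta)\big)\Big]_{\xi=\xi_1}^{\xi=\xi_2}-c_K\mathbf 1_K(\eta)\int_{\xi_1}^{\xi_2}(q-q_*)^2\,d\xi.
\]
Since $0\le Y\le\log4-\log G$, the bounds \eqref{bds} and \eqref{far} give $|D|+|F|\le C(1+\eta^2)$.

The function $D$ satisfies two conditions at the wall. First, no slip gives $q^2\le C\eta$, so that $Y\le C\eta^{3/2}$ for small $\eta$. Hence
\begin{equation}\label{bc1}
\lim_{\eta\to0}\frac{D(\eta)}\eta=0.
\end{equation}
Second, there is no reverse flow, so $Y\ge0$ and $D\ge-(\xi_2-\xi_1)Y_*\ge-C\eta^2$. Hence
\begin{equation}\label{bc2}
\liminf_{\eta\to0}\frac{D(\eta)}{\eta^{4/3}}\ge0.
\end{equation}
Suppose that \eqref{monoineq} fails. Since $U^2G=g$, this means that $\int_0^\infty\chi F<0$. Proposition \ref{hopf} then shows that \eqref{bc1} and \eqref{bc2} cannot both hold, a contradiction.\qed

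\section{Proof of Theorem \ref{T2}}

\subsection{Reformulation of Theorem \ref{T2}}

We use two known results, in the form stated in \cite[Section 2]{SWZ}. The first is due to Oleinik \cite[Section 2.1]{OS}, and the second is \cite[Lemma 4]{MS}. Let $U$ be smooth and positive on $[0,\infty)$, and let $u_0\in\cK$.
\begin{itemize}
\item[(O)] There is an attached solution on a maximal interval $[0,x^*)$. It is nondecreasing in $y$. For each $\bar x<x^*$ there are $y_0,a_0>0$ such that $u_y\ge a_0$ on $[0,\bar x]\times[0,y_0]$.
\item[(E)] Let $x^*<\infty$, and suppose that $w_\psi(x_0,\psi)\ge a$ for $0\le\psi\le\psi_0$ at some $x_0<x^*$, where $a,\psi_0>0$. Then the solution extends to $[0,x_0+\delta]$. Here $\delta>0$ depends only on $a$, $\psi_0$, and the values of $\min U$ and $\max|p'|$ on $[0,x^*+1]$.
\end{itemize}
The next lemma is proved in \cite[Section 3]{SWZ} for $p'=1$. We repeat the short argument for general $p'\ge0$.

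\begin{Lemma}\label{cont}
If $U$ is nonincreasing and $x^*<\infty$, then $u_y(x,0)\to0$ as $x\to x^*$.
\end{Lemma}
\textbf{Proof.} By interior parabolic regularity, $w$ is smooth for $x,\psi>0$. Differentiating \eqref{VM} in $x$, we see that $z=u_{yy}=\frac12\sqrt w\,w_{\psi\psi}$ satisfies
\[
z_x=\sqrt w\,z_{\psi\psi}+\frac{z(z-p')}w,\qquad z|_{\psi=0}=p'\ge0.
\]
The last term in the equation is positive where $z<0$. Choose $C_1>0$ with $u_0''\ge-C_1$. Lemma \ref{wmp}, applied to $-z-C_1$, gives $u_{yy}\ge-C_1$ for all $x<x^*$.

Suppose that $u_y(x_j,0)\ge\varepsilon>0$ along a sequence $x_j\to x^*$. Then $w_\psi=2u_y\ge\varepsilon$ at $x=x_j$ for $y\le y_1=\varepsilon/(2C_1)$. This range contains $0\le\psi\le\varepsilon y_1^2/4$. By (E) the solution extends past $x^*$, which contradicts maximality.\qed

Part (i) of Theorem \ref{T2} now follows. If an attached solution exists on $[0,X)$, then Theorem \ref{T1} with $x_1=1$ gives $x^{m_*-m}\ge c_*2^{-m}$ for $1<x<X$. Thus $X\le X_m$. Data in $\cK$ satisfy \eqref{data}, so $x^*\le X_m$ and Lemma \ref{cont} applies.

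For part (ii), let $0<m\le m_*$. In the rest of this section we use the variables \eqref{var} with $\ell$ replaced by
\[
\tilde\ell=\Big(\frac{2(1+x)^{1-m}}{1-m}\Big)^{1/2}.
\]
Since $\tilde\ell\tilde\ell'=U$, equation \eqref{Weq} still holds, now with the constant $b=2m/(1-m)\le b_*$. The station $x=0$ corresponds to a finite value $\xi_0$. We consider data $u_0\in\cK$ such that
\begin{equation}\label{above}
W(\xi_0,\eta)>W_*(\eta)\qquad\text{for all }\eta>0.
\end{equation}

Such data exist. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta(s)=s$ near $0$ and $\vartheta=1$ on $[2,\infty)$. For large $\lambda$ set $u_0(y)=\vartheta(\lambda y+my^2/2)$. Since $p'(0)=m$, this profile belongs to $\cK$. Where $u_0<1$ we have $y\le2/\lambda$, $u_0\ge c\lambda y$ and $\psi\le yu_0\le2/\lambda$. Hence $w\ge c\lambda\psi$ there, while $W_*\le C\eta^{4/3}$. Elsewhere $W=1>W_*$. So \eqref{above} holds when $\lambda$ is large.

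By (O), part (ii) is reduced to the following statement.

\begin{Theorem}\label{glob}
If $0<m\le m_*$ and $u_0\in\cK$ satisfies \eqref{above}, then $x^*=\infty$.
\end{Theorem}

\subsection{Proof of Theorem \ref{glob}}

Assume that $x^*<\infty$, and let $\xi^*$ be the corresponding value of $\xi$. We first prove a comparison principle.

\begin{Lemma}\label{comp}
Let $\mathcal I=(0,1)$ or $(0,\infty)$. Let $\underline W\in C(\overline{\mathcal I})\cap C^2(\mathcal I)$ be a steady solution of \eqref{Weq} with $b_*$ in place of $b$, such that $0<\underline W\le1$ and $\underline W'\ge0$ in $\mathcal I$. If $W\ge\underline W$ at $\xi=\xi_0$ and on $[\xi_0,\xi^*)\times\partial\mathcal I$, then $W\ge\underline W$ on $[\xi_0,\xi^*)\times\mathcal I$.
\end{Lemma}
\textbf{Proof.} Since $b\le b_*$, the difference $d=\underline W-W$ satisfies
\begin{equation}\label{deq}
d_\xi\le\sqrt W\,d_{\eta\eta}+\eta d_\eta+\gamma d,\qquad \gamma=2b+\frac{\underline W''}{\sqrt W+\sqrt{\underline W}}.
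\end{equation}
The steady equation gives $\sqrt{\underline W}\,\underline W''\le2b_*<1$. Thus $\gamma\le1+1/W$ wherever $d>0$.

Fix $\bar\xi<\xi^*$. By (O), $W\ge c\min\{\eta,1\}$ for $\xi\le\bar\xi$. For large $M$, the function $\Psi=e^{M\xi}(1+\eta^{1/4})$ then satisfies
\[
\Psi_\xi>\sqrt W\,\Psi_{\eta\eta}+\eta\Psi_\eta+(1+1/W)\Psi .
\]
Indeed, for small $\eta$ the first term on the right is at most $-ce^{M\xi}\eta^{-5/4}$, and the other two are at most $Ce^{M\xi}\eta^{-1}$. For the remaining $\eta$ it suffices to take $M$ large.

If $d$ were positive somewhere in $\xi\le\bar\xi$, then $d/\Psi$ would attain a positive maximum $\varepsilon$ at a point with $\xi>\xi_0$ and $\eta\in\mathcal I$. At that point $d=\varepsilon\Psi$, $d_\eta=\varepsilon\Psi_\eta$, $d_{\eta\eta}\le\varepsilon\Psi_{\eta\eta}$ and $d_\xi\ge\varepsilon\Psi_\xi$. This contradicts \eqref{deq}.\qed

In particular $W\ge W_*$. Because $W_*'(0)=0$, this alone does not keep the skin friction away from zero. For that we need a second Hopf lemma, which holds uniformly up to $\xi^*$.

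\begin{Proposition}\label{hopf2}
There is $k>0$ such that $W_\eta(\xi,0)\ge2k$ for all $\xi\in[\xi_0,\xi^*)$.
\end{Proposition}
\textbf{Proof.} On $[\xi_0,\xi^*)\times[\frac12,\frac32]$ we have $0<c\le W_*\le W\le1$. By \eqref{deq}, $W-W_*$ is there a nonnegative supersolution of a uniformly parabolic equation with bounded coefficients. By \eqref{above}, it is at least some $\delta_0>0$ at $\xi=\xi_0$. For large $M$, the function
\[
\delta_0e^{-M(\xi-\xi_0)}\cos^2\big(\pi(\eta-1)\big)
\]
is a subsolution of the same equation. Indeed, its second derivative dominates near $\eta=\frac12$ and $\eta=\frac32$, and the term containing $M$ dominates elsewhere. Hence there is $\delta>0$ such that
\begin{equation}\label{gap}
W(\xi,1)\ge W_*(1)+\delta\qquad\text{for }\xi_0\le\xi<\xi^*.
\end{equation}

For small $k>0$, let $f_k$ solve \eqref{FS} with $b=b_*$ and $f_k''(0)=k$. Define $W_k$ on $[0,1]$ by $W_k(f_k)=f_k'^2$. It is an increasing steady solution of \eqref{Weq} with parameter $b_*$, and $W_k'(f_k)=2f_k''$. As $k\to0$, we have $f_k\to f$ in $C^2$ on compact sets, and $f_k^{-1}\to f^{-1}$ uniformly on $[0,1]$. Therefore $W_k\to W_*$ in $C^1[0,1]$.

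Since $W_\eta(\xi_0,0)>0=W_*'(0)$, condition \eqref{above} implies $W(\xi_0,\eta)-W_*(\eta)\ge c\eta$ on $[0,1]$. We can thus fix $k$ so small that
\[
W_k<1\ \text{ and }\ W_k\le W(\xi_0,\cdot)\ \text{ on }[0,1],\qquad W_k(1)\le W_*(1)+\delta.
\]
By \eqref{gap} and Lemma \ref{comp}, $W\ge W_k$ on $[\xi_0,\xi^*)\times[0,1]$. Both functions vanish at $\eta=0$, so $W_\eta(\xi,0)\ge W_k'(0)=2k$.\qed

\noindent\textbf{Proof of Theorem \ref{glob}.} By Proposition \ref{hopf2},
\[
u_y(x,0)=\frac{U^2}{2\tilde\ell}\,W_\eta(\xi,0)\ge\frac{k\,U(x^*)^2}{\tilde\ell(x^*)}>0\qquad\text{for }x<x^*.
\]
This contradicts Lemma \ref{cont}.\qed

\section{Proof of Theorem \ref{T3}}

We return to the length $\ell$ of \eqref{psi}. Suppose that $x^{m_*}U(x)$ does not tend to infinity. Then it is bounded along some sequence $x_j\to\infty$. By \eqref{Ebds} and Lemma \ref{len},
\[
\cE(x_j)\le b_*\log7+(2+b_*)\log\big(x_j^{m_*}U(x_j)\big)\le C.
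\]
Apply \eqref{monoineq} between $1$ and $x_j$, and let $j\to\infty$. Lemma \ref{len} also gives $d\xi/dx=U/\ell^2\ge1/(7x)$. Therefore
\[
\frac{c_K}7\,\min_K\chi\int_1^\infty\!\!\int_K(q-q_*)^2\,d\eta\,\frac{dx}x\le C-\cE(1)<\infty,
\]
which is the second alternative of the theorem.\qed

\end{document}
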